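\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{formula}{}[section]
\newtheorem{proposition}[formula]{Proposition}
\newtheorem{corollary}[formula]{Corollary}
\newtheorem{lemma}[formula]{Lemma}
\newtheorem{theorem}[formula]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[formula]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\Z{\mathbb Z}
\def\RZ{\mathcal R}
\def\st{\operatorname{st}}
\def\lk{\operatorname{lk}}
\def\Sq{\operatorname{Sq}}
\def\Sym{\operatorname{Sym}}
\def\Tor{\operatorname{Tor}}

\begin{document}

\title{Cohomological rigidity of aspherical small covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A small cover is a closed $n$-manifold glued from $2^n$ copies of a simple $n$-polytope. It is aspherical exactly when the polytope is flag. The cohomology ring over $\Z_2$ is known to determine small covers over cubes, prisms, Pogorelov polytopes and some other special flag polytopes, and it is known not to determine small covers in general. We prove that it determines every aspherical small cover, in every dimension. Moreover, every isomorphism of graded rings is induced by a homeomorphism, and for $n\leqslant4$ by a diffeomorphism. We also classify these manifolds combinatorially: two of them are homeomorphic if and only if their characteristic pairs are connected by explicit moves called twists. The main step is a description of all isomorphisms between quotients of the mod $2$ face rings of flag homology spheres by regular sequences of linear forms. As an example we classify the small covers over almost Pogorelov polytopes.
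\end{abstract}

\maketitle

\section*{Introduction}
Let $P$ be a simple $n$-polytope with facets $F_1,\dots,F_m$. A {\it characteristic function} $\Lambda$ assigns to each facet $F_i$ a vector $\lambda_i\in\Z_2^n$ so that the vectors at every vertex form a basis. M.~Davis and T.~Januszkiewicz \cite{DJ91} associated with these data a closed smooth manifold, the {\it small cover}
$$
M(P,\Lambda)=\Z_2^n\times P/\sim,\qquad (g,p)\sim(g',p)\ \text{ if }\ g+g'\in\langle\lambda_i\colon p\in F_i\rangle .
$$
Real loci of smooth projective toric varieties are small covers. The manifold depends only on $\Lambda$ and on the simplicial sphere $K_P$ dual to $\partial P$. Two pairs are {\it equivalent} if they differ by a combinatorial equivalence and a change of basis in $\Z_2^n$. The manifold $M(P,\Lambda)$ is aspherical if and only if $P$ is {\it flag}, that is, pairwise intersecting facets always have a common point (see \cite{D08}). All cohomology below is taken over $\Z_2$.

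\begin{definition}
A family of manifolds is {\it cohomologically rigid} if any two of its members with isomorphic graded cohomology rings are homeomorphic. It is {\it strongly} cohomologically rigid if each such isomorphism is induced by a homeomorphism.
\end{definition}

Y.~Kamishima and M.~Masuda \cite{KM09} posed the rigidity problem for real toric manifolds and solved it over cubes. Masuda \cite{M10} then found counterexamples over products of two simplices. This led S.~Choi, M.~Masuda and D.~Y.~Suh \cite[Problem 4.6]{CMS11} to ask over which polytopes small covers are cohomologically rigid.

Positive answers have been obtained for particular classes of flag polytopes. Strong rigidity over cubes was proved in \cite{CMO17}, rigidity over $3$-dimensional prisms in \cite{CL11}, and rigidity of symplectic small covers over products of two polygons in \cite{C26}. Another line of work starts from {\it $B$-rigidity}, which means that $P$ is determined by the cohomology ring of its moment-angle manifold. F.~Fan, J.~Ma and X.~Wang \cite{FMW15} established it for {\it Pogorelov polytopes}, the flag $3$-polytopes without $4$-belts. This gave the following result.

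\begin{theorem}[\cite{BEMPP17}]\label{Pog}
Small covers over Pogorelov polytopes have isomorphic graded cohomology rings if and only if their characteristic pairs are equivalent.
\end{theorem}

The method was carried over in \cite{FMW20} to flag spheres of any dimension satisfying the separable circuit condition. Its main obstacle is the presence of $4$-belts. N.~Erokhovets \cite{E20} studied the first class in which they occur, the {\it almost Pogorelov polytopes}, where every $4$-belt surrounds a quadrangle. He showed that membership in this class is $B$-rigid and that the annihilator lemma of \cite{FMW15} fails there. In \cite{E20b} he deduced rigidity of the canonical small covers over ideal almost Pogorelov polytopes.

We treat all flag polytopes and all characteristic functions.

\begin{theorem}\label{main}
Let $M$ be an aspherical small cover of dimension $n$, and let $M'$ be any small cover. Then every isomorphism of graded rings $H^*(M';\Z_2)\to H^*(M;\Z_2)$ is induced by a homeomorphism $M\to M'$. For $n\leqslant4$ it is induced by a diffeomorphism.
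\end{theorem}

In contrast with Theorem \ref{Pog}, the pair $(P,\Lambda)$ is not determined by the ring in general. All the ambiguity comes from one move.

\begin{definition}\label{twist0}
Let $K$ be a flag $\Z_2$-homology sphere on $[m]=\{1,\dots,m\}$ with a characteristic function $\Lambda$. Suppose that $[m]=\{a,b\}\sqcup N\sqcup H\sqcup H^*$, where $a$ and $b$ are not adjacent, both are adjacent to all vertices of $N$, and no edge joins $H$ to $H^*$. Let $\theta$ be a linear functional on $\Z_2^n$ with $\theta(\lambda_a)=\theta(\lambda_b)=1$ and $\theta(\lambda_i)=0$ for $i\in N$. The {\it twist} interchanges $a$ and $b$ in all simplices meeting $H$, and replaces $\lambda_j$ by $\lambda_j+\theta(\lambda_j)(\lambda_a+\lambda_b)$ for all $j\in H$.
\end{definition}

\begin{theorem}\label{class}
For flag polytopes $P$ and $P'$ the following are equivalent:
\begin{enumerate}
\item $M(P,\Lambda)$ and $M(P',\Lambda')$ are homeomorphic;
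\item their fundamental groups are isomorphic;
\item their graded cohomology rings over $\Z_2$ are isomorphic;
\item $(K_P,\Lambda)$ and $(K_{P'},\Lambda')$ are connected by twists and equivalences.
\end{enumerate}
\end{theorem}

The paper is organized as follows.

In Section \ref{Fsec} we restate the problem as a comparison of two presentations, or {\it frames}, of one algebra.

In Section \ref{Tsec} we realize twists geometrically (Proposition \ref{geom}).

In Section \ref{Lsec} we lift the relations of one frame towards the face ring of the other. Using $\Sq^1$ we show that twists reduce the number of relations which do not lift, unless a certain triple product is nonzero (Lemma \ref{reduce}).

In Section \ref{Nsec} we show that a nonzero triple product forces a cyclic decomposition of the sphere, a {\it necklace}. In Section \ref{Rsec} we prove that necklaces are determined by the algebra.

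In Sections \ref{Psec} and \ref{Ssec} we match the necklaces of two frames by reducing to a statement about polygons.

In Section \ref{Msec} we prove the main theorems. Section \ref{Esec} contains examples.

\begin{remark}
On the level of spheres a twist is a regluing of the kind studied by F.~Bosio \cite{B17}; see also the puzzle moves in \cite{FMW20}. Its prototype is the Whitney twist of a graph \cite{W33}. For cubes and prisms, moves with the same purpose appear in \cite{CMO17,CL11}. In Section \ref{Rsec} we use the passage to the $\Tor$-algebra from \cite{CPS10}, and the product of three-dimensional classes of a moment-angle manifold, which is the basic tool for $4$-belts in \cite{BEMPP17,E20}.
\end{remark}

\begin{remark}
The integral analogue of Theorem \ref{main} is false: quasitoric manifolds over the cube $I^n$, $n\geqslant4$, are not cohomologically rigid \cite{FGIL26}. Pairs of classes with zero product play a role in that paper as well. For $n\geqslant5$ we do not prove that the homeomorphism in Theorem \ref{main} can be chosen smooth.
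\end{remark}

\section{Cohomology rings of small covers and their frames}\label{Fsec}
For background on face rings we refer to \cite{BP15,S96}. The case $n=1$ is trivial, so let $n\geqslant2$. By a {\it sphere} we mean a flag $\Z_2$-homology sphere (a flag Gorenstein* complex) $K$ of dimension $n-1$ on $[m]$. Its {\it facets} and {\it ridges} are the faces with $n$ and $n-1$ vertices. A {\it nonedge} is a pair of distinct nonadjacent vertices.

For $J\subset[m]$ let $K_J$ be the full subcomplex. We call $J$ connected if $K_J$ is. Let $\overline J$ consist of $J$ and all neighbours of its vertices, and let $J^\perp$ be the set of vertices adjacent to every vertex of $J$. Put $B_i=[m]\setminus\overline{\{i\}}$. Links in $K$ are flag homology spheres, hence pseudomanifolds without boundary. Alexander duality gives isomorphisms, natural in $J$,
\begin{equation}\label{AD}
\widetilde H^0(K_{[m]\setminus J})\simeq\widetilde H_{n-2}(K_J).
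\end{equation}
In particular, $[m]\setminus J$ is connected if $K_J$ is a cone. Each $B_i$ is nonempty and connected.

Let $S=\Z_2[x_1,\dots,x_m]$, and let $\Z_2[K]=S/I_K$ be the face ring, with $\deg x_i=1$. We regard a linear form $X=\sum X(i)x_i$ as a function on $[m]$ and put $X|_J=\sum_{i\in J}X(i)x_i$. Two linear forms have zero product in $\Z_2[K]$ exactly when their supports are disjoint and not joined by an edge.

\begin{definition}
A {\it frame} of a graded algebra $A$ is a sphere $K$ together with a graded surjection $\Z_2[K]\to A$, $x_i\mapsto v_i$, whose kernel is generated by a regular sequence of linear forms $\theta_1,\dots,\theta_r$. Their span is denoted by $\Theta$. Frames differing only by the names of vertices are identified.
\end{definition}

By \cite{DJ91} the ring $H^*(M(P,\Lambda))$ has a frame with $K=K_P$ and $r=n$, in which $\Theta$ consists of the forms $\sum\theta(\lambda_i)x_i$, $\theta\in(\Z_2^n)^*$. We allow $r<n$ for the sake of induction. The Hilbert series of $A$ determines $n$, $r$ and $m$.

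Put $V=A_1$ and $V_J=\langle v_j\colon j\in J\rangle$. The class in $V$ of a linear form $X$ is written $[X]$, and $X$ is called its {\it representative}. Let $R$ be the kernel of $\Sym^2V\to A_2$. For a nonedge $e=\{i,j\}$ put $q_e=q_{ij}=v_iv_j\in R$. Let $R_J$ be the span of all $q_e$ with $e\cap J\ne\varnothing$. We use two standard facts constantly.

\smallskip
{\bf (F1)} A nonzero form in $\Theta$ does not vanish identically on any facet. The rings $\Z_2[K]$ and $\Z_2[\st\sigma]$, $\sigma\in K$, are free over $\Z_2[\Theta]$. So a relation $\sum\theta_sL_s=0$ in one of them forces all $L_s$ into the ideal $(\Theta)$. The kernel of $\Sym V\to A$ is $I_K/\Theta I_K$, and the $q_e$ form a basis of $R$.

{\bf (F2)} For $\sigma\in K$ the annihilator of $v_\sigma=\prod_{i\in\sigma}v_i$ is generated by the $v_j$ with $j\notin\st\sigma$, and the annihilator of this ideal is $(v_\sigma)$. Thus $v_\sigma\ne0$. An element $y\in V$ annihilates $v_\sigma$ if and only if it has a representative vanishing on $\st\sigma$, and this representative is unique. An element of $A$ is divisible by $v_i$ if and only if it annihilates $V_{B_i}$.

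\smallskip
To see (F2), note that in the Gorenstein ring $\Z_2[K]$ the two ideals are annihilators of each other. The quotient $\Z_2[\st\sigma]$ is Cohen--Macaulay of dimension $n$, hence so is $\Z_2[K]/(x_\sigma)$ by linkage \cite{PS74}. Therefore the statement persists modulo $\Theta$. By (F2) a frame is determined by the elements $v_i$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Let $O\ne\varnothing$ be connected and $G=[m]\setminus\overline O$. Then the annihilator of $V_O$ in $V$ is $V_G$, and $\dim V_G=|G|$.
\item If $j$ and $k$ are adjacent, then $v_jV\cap v_kV=\langle v_jv_k\rangle$ in $A_2$.
\item Let $G\subset[m]$, and let $\mathcal X\ne\varnothing$ be a set of nonzero linear forms annihilating all $x_j$, $j\in G$, in $\Z_2[K]$. If the annihilator of $[\mathcal X]$ in $V$ is $V_G$, then $R\cap V_GV=R_G$ in $\Sym^2V$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The stars of adjacent vertices share a facet. So if $yV_O=0$, the representatives of $y$ vanishing on $\st k$, $k\in O$, all coincide. The dimension is given by (F1).

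(2) Let $v_jy\in v_kV$. Then $yv_jv_l=0$ for all $l\in B_k\cap\lk j$. These vertices $l$ form a connected set, and the stars $\st\{j,l\}$ cover all vertices of $\st j$ except $k$. As in (1), $y$ has a representative vanishing at all these vertices.

(3) Let a quadric $q\in I_K$ be congruent to $\sum\theta_sL_s$ modulo $(x_j\colon j\in G)$. Multiplying by $X\in\mathcal X$ and using (F1) we get $[L_s][X]=0$, so $[L_s]\in V_G$. Hence $q$ is congruent to some $\gamma\in\Z_2[\Theta]$. Then $\gamma X=0$ in $\Z_2[K]$, so $\gamma=0$.
\end{proof}

\section{Twists and their geometric realization}\label{Tsec}
The data of a {\it twist at a nonedge} $e=\{a,b\}$ of a frame consist of a partition $[m]=e\sqcup N\sqcup H\sqcup H^*$ and a form $\theta\in\Theta$. We require that $N\subset e^\perp$, that no edge join $H$ to $H^*$, and that $\theta=x_a+x_b+\theta|_H+\theta|_{H^*}$. Put $\eta=[\theta|_H]$, $\eta^*=[\theta|_{H^*}]$ and
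\begin{equation}\label{tw}
\tilde v_a=v_a+\eta=v_b+\eta^*,\qquad\tilde v_b=v_b+\eta=v_a+\eta^*,\qquad\tilde v_j=v_j\quad(j\notin e).
\end{equation}
Let $\widetilde K$ be the flag complex obtained by interchanging $a$ and $b$ in the simplices meeting $H$. We call $\eta$ the {\it shift} of the twist. Exchanging $H$ and $H^*$ only renames $a$ and $b$. If $H$ or $H^*$ is empty, the twist is {\it trivial}.

\begin{lemma}
$(\widetilde K,\tilde v)$ is a frame of $A$.
\end{lemma}
\begin{proof}
Let $R_0$ be the span of the $q_{jk}$ with $j\in H$, $k\in H^*$. These products do not change. We have $\tilde v_a\tilde v_b=q_e+\eta\eta^*$ in $\Sym^2V$. Together with (\ref{tw}) this shows that, modulo $R_0$, the products along the nonedges of $\widetilde K$ are the products along the nonedges of $K$. So they span $R$. In particular, $v_av_b$ is a polynomial in the $\tilde v_i$, so the $\tilde v_i$ span $V$.

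Thus $A$ is a quotient of $\Z_2[\widetilde K]$ by $r$ linear forms. Since $\widetilde K$ and $K$ have the same $f$-vector, comparison of Hilbert series shows that these forms are a regular sequence \cite{S78}. Hence $\Z_2[\widetilde K]$ is Gorenstein with $h_n\ne0$, and $\widetilde K$ is a sphere \cite[Theorem II.5.1]{S96}.
\end{proof}

For $r=n$, rewriting the linear relations in terms of the $\tilde v_i$ gives Definition \ref{twist0}. A twist at $e$ changes neither $K_{[m]\setminus e}$, nor $e^\perp$, nor $v_a+v_b$. So the data of any twist at $e$ remain valid after it. Therefore {\it twists at the same nonedge can be performed in succession, and their shifts add up}. In particular, a twist is invertible. Our algebraic result, proved in Section \ref{Msec}, is the following.

\begin{theorem}\label{alg}
Any two frames of an algebra are connected by twists.
\end{theorem}

Now let $r=n$. Consider the cubical complex
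$$
\RZ_K=\{t\in[-1,1]^m\colon\{i\colon|t_i|<1\}\in K\}.
$$
The dual group $V^*$ acts on it freely by $t_i\mapsto(-1)^{g(v_i)}t_i$. For $K=K_P$ the quotient is the small cover, and each $v\in V$ is the class of the line bundle given by the corresponding character of $V^*$ \cite{DJ91}.

\begin{proposition}\label{geom}
If $r=n$ and $\widetilde K$ is obtained from $K$ by a twist, then there is a $V^*$-equivariant homotopy equivalence $\RZ_K\to\RZ_{\widetilde K}$. If $n\leqslant4$ and $K$ is a PL sphere, then $\widetilde K$ is a PL sphere and there is an equivariant PL homeomorphism.
\end{proposition}
\begin{proof}
Write $\RZ_K=\RZ\cup\RZ^*$, where $\RZ$ is given by $|t_j|=1$ for $j\in H^*$, and $\RZ^*$ by $|t_j|=1$ for $j\in H$. The intersection $\RZ^0$ is the product of the circle $\partial[-1,1]^2$, with coordinates $(t_a,t_b)$, and a complex in the other coordinates. Decompose $\RZ_{\widetilde K}$ in the same way. Put $\varepsilon=\prod_{j\in H}t_j^{\theta(j)}$ and $\varepsilon^*=\prod_{j\in H^*}t_j^{\theta(j)}$. Keeping the other coordinates fixed, define
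$$
(t_a,t_b)\mapsto\varepsilon\cdot(t_a,t_b)\ \text{ on }\RZ^*,\qquad(t_a,t_b)\mapsto\varepsilon^*\cdot(-t_b,t_a)\ \text{ on }\RZ .
$$
These are isomorphisms onto the corresponding parts of $\RZ_{\widetilde K}$, and they are equivariant by (\ref{tw}). On each circle of $\RZ^0$ they differ by a quarter turn. Sliding through this quarter turn at constant speed is a PL isotopy. It is equivariant, because $V^*$ acts on the circles by isometries. We obtain an equivariant PL homeomorphism from $\RZ\cup(\RZ^0\times[0,1])\cup\RZ^*$ to the analogous double mapping cylinder for $\widetilde K$. This proves the first claim.

Let $n\leqslant4$. By (\ref{AD}) the unordered partition $H\sqcup H^*$ corresponds to a class in $\widetilde H_{n-3}(K_N)$. For fixed $\theta$ the shift modulo $v_a+v_b$ depends additively on this class. The group $\widetilde H_{n-3}(K_N)$ is generated by full subcomplexes which are $(n-3)$-spheres: chordless cycles of length at least $4$, nonedges, or the empty set. So the twist is a composition of twists for which $K_N$ is such a sphere.

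In that case $K_{e\cup N}$ is a PL $(n-2)$-sphere, and it bounds two PL balls in $K$ by the Schoenflies theorem in dimensions at most $3$. Hence $\widetilde K$ is a PL sphere, and $\RZ$ and $\RZ^*$ are PL manifolds with boundary $\RZ^0$. Collars in the quotient manifolds identify the double mapping cylinders equivariantly with $\RZ_K$ and $\RZ_{\widetilde K}$.
\end{proof}

\section{Lifting of quadratic relations}\label{Lsec}
Let $A=\widehat A/(t)$, where $\widehat A$ is an algebra admitting a frame and $t\in\widehat A_1$ is not a zero divisor. The derivation $\Sq^1$ of $S$, which squares linear forms, descends to $\widehat A$.

A {\it zero pair} is a pair $(y,z)$ in $V$ with $yz=0$ in $A$. It is {\it liftable} if it has lifts $Y,Z\in\widehat A_1$ with $YZ=0$. For arbitrary lifts we have $YZ=tL$ with $L\in\widehat A_1$. Applying $\Sq^1$ gives $tL(Y+Z)=tL(t+L)$. Hence
\begin{equation}\label{res}
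L\cdot(L+Y+Z+t)=0,\qquad(L+Y)\cdot(L+Z)=0 .
\end{equation}
Replacing $Y$ by $Y+t$ replaces $L$ by $L+Z$ and interchanges these two unordered zero pairs. So together they do not depend on the lifts. Their images
$$
(\ell,\ \ell+y+z),\qquad(\ell+y,\ \ell+z)
$$
in $A$ are called the {\it resolutions} of $(y,z)$. They are liftable, and their products add up to $yz$ in $\Sym^2V$. If $XY=0$, then $XL=0$. Consequently:

\smallskip
$(*)$ {\it An element of $\widehat A_1$ annihilating some lift of $y$ or of $z$ annihilates a member of each pair in \textup{(\ref{res})}.}

\smallskip
Fix a frame $K$ of $A$ and a nonedge $e=\{a,b\}$. Put $\chi=v_a+v_b$ and $J=[m]\setminus(e\cup e^\perp)$. A zero pair $(y,z)$ is {\it $e$-admissible} if $y+z=\chi$ and each $v_j$, $j\in J$, annihilates $y$ or $z$.

\begin{lemma}\label{adm}
If $(y,z)$ is $e$-admissible, then $y\in\eta+\langle v_a,v_b\rangle$, where $\eta$ is a sum of shifts of twists at $e$. If in addition $q_e$ has coefficient $1$ in $yz\in R$, then $\{y,z\}=\{v_a+\eta,v_b+\eta\}$.
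\end{lemma}
\begin{proof}
Pass from $A$ to $\Z_2[K]$ through the algebras $\Z_2[K]/(\theta_1,\dots,\theta_s)$, at each step replacing every zero pair by the two pairs (\ref{res}). By (F2), an element annihilated by $x_j$ has a lift annihilated by $x_j$, so $(*)$ applies at each step. We obtain zero pairs $(Y,Z)$ in $\Z_2[K]$ such that $\theta=Y+Z+x_a+x_b$ lies in $\Theta$ and each $x_j$, $j\in J$, annihilates $Y$ or $Z$. Modulo $\chi$, the element $y$ is the sum of the classes $[Y]$.

Consider one of these pairs. If one of $Y$, $Z$, $\theta$ is zero, then $[Y]\in\langle v_a,v_b\rangle$. Assume that all three are nonzero. For $j\in J$ one of $Y,Z$ vanishes on $\st j$. Since $j$ is not adjacent to both $a$ and $b$, a vertex or an edge of $K_J$ lies in a facet disjoint from $e$. On this facet $Y+Z=\theta\ne0$. It follows that for each component $J_s$ of $J$ exactly one of $Y,Z$ vanishes on $\overline{J_s}$. Moreover $e\subset\overline{J_s}$, because $J\cup\{a\}$ and $J\cup\{b\}$ are complements of cones and so are connected.

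If $Y(a)=1$, then $Z$ vanishes on $\st a$ and on all $\overline{J_s}$. This forces $J=\varnothing$, $Z=x_b$, $Y=x_a$ and $\theta=0$, a contradiction. By symmetry, $Y$ and $Z$ vanish on $e$. Let $H$ be the union of the support of $Y$ and those $J_s$ for which $Z$ vanishes on $\overline{J_s}$. Let $H^*$ be the union of the support of $Z$ and the other $J_s$. With $\theta$ these sets define a twist at $e$ with shift $[Y]$. This proves the first claim.

The map $u\mapsto u(u+\chi)\in\Sym^2V$ is additive. It sends $v_a$ and $v_b$ to $q_e$, and it sends a shift to a sum of other basis elements. This gives the second claim.
\end{proof}

Now let $K'$ be a second frame of $A$, with $r\geqslant1$. Objects belonging to it carry a prime. Let $\widehat A$ be the quotient of $\Z_2[K']$ by a hyperplane of $\Theta'$, and let $t$ generate the image of $\Theta'$. A nonedge $\{i,j\}$ of $K$ is {\it liftable} if $(v_i,v_j)$ is. We need one more observation.

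\smallskip
$(**)$ {\it Let $X_j,X_k$ be lifts of $v_j,v_k$, where $j$ and $k$ are adjacent in $K$. If $X$ and $X'$ are lifts of one element of $V$ and $XX_j=X'X_k=0$, then $X=X'$.}

\smallskip
Indeed, $X+X'$ annihilates $X_jX_k\ne0$, while a nonzero difference of two lifts is not a zero divisor. The same holds for lifts to $\Z_2[K']$.

For pairwise nonadjacent vertices $a,b,c$ of $K$ choose lifts $X_a,X_b,X_c$. Let $\tau(a,b,c)\in A_2$ be the image of $X_aX_bX_c/t$. It does not depend on the lifts, and it is divisible by each of $v_a,v_b,v_c$.

\begin{lemma}\label{reduce}
Let $e=\{a,b\}$ be a nonedge with $\tau(a,b,j)=0$ for all $j\in B_a\cap B_b$. Then both resolutions of $(v_a,v_b)$ are $e$-admissible. If $e$ is not liftable, then some sequence of twists at $e$ decreases the number of nonedges which are not liftable.
\end{lemma}
\begin{proof}
Let $j\in J$, say $j\in B_a$. Write $X_aX_b=tL$ and $X_aX_j=tL_1$. Then $X_jL=X_bL_1$. If $j\in B_b$, then $v_j\ell=\tau(a,b,j)=0$. Otherwise $v_j\ell\in\{0,v_jv_b\}$ by Lemma \ref{basic}(2). As $v_jv_a=0$, in both cases $v_j$ annihilates a member of each resolution.

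One of the two resolutions has coefficient $1$ at $q_e$. By Lemma \ref{adm}, twists at $e$ replace $(v_a,v_b)$ by this resolution, and $e$ becomes liftable. Nonedges disjoint from $e$ are unaffected. It remains to check, for $j\in J$, that the number of liftable nonedges among $\{a,j\}$ and $\{b,j\}$ does not drop. If it was $1$, this follows from $(*)$. If it was $2$, choose lifts with $X_jX_a=X_j'X_b=0$. Then $X_jL=X_j'L=0$, and $L\ne0$ because $e$ was not liftable. Hence $X_j=X_j'$. This element annihilates $X_a$, $X_b$ and $L$, and therefore it annihilates lifts of both new generators.
\end{proof}

\section{Necklaces}\label{Nsec}
We now describe a frame in which a triple product is nonzero. In a cyclically ordered set, a {\it gap} is a pair of consecutive elements.

\begin{proposition}\label{neck}
Let $0\ne f\in A_2$ be divisible by $v_a$, $v_b$ and $v_c$, where $b,c\in B_a$ are distinct. Put $N=\{a,b,c\}^\perp$ and $C=N^\perp$.
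\begin{enumerate}
\item $K_N$ is pure of dimension $n-3$, and its only nonzero $(n-3)$-cycle is the sum of all its maximal faces.
\item $C$ lies in a chordless cycle of length at least $4$, which orders it cyclically. The set $[m]\setminus(N\cup C)$ is a disjoint union of sets $G_g$ indexed by the gaps $g$ of $C$. Every face of $K$ lies in one of the sets $D_g=G_g\cup N\cup g$. If $g$ is an edge, then $G_g=\varnothing$. Otherwise $G_g$ is nonempty and connected, and $\overline{G_g}=D_g$.
\item The space $\Theta_N=\{\theta\in\Theta\colon\theta|_N=0\}$ has dimension $2$. For $d\in C$ it contains exactly one nonzero form $\theta_d$ vanishing at $d$, and $f=v_d\,[\theta_d|_{D_g}]$ for both gaps $g\ni d$.
\item $N=\{i\colon v_if\ne0\}$ and $C=\{i\colon v_i\text{ divides }f\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each $j\notin N$ lies in $B_a\cup B_b\cup B_c$, so $v_jf=0$. By (F2), for any $d\in C$ we may write $f=v_dy$. For each vertex $l\notin N$ of $\lk d$ the element $y$ has a representative vanishing on $\st\{d,l\}$. This representative depends only on the component of $l$ in the complement of $N$ in $\lk d$. A ridge lies in only two facets, so $\dim K_N\leqslant n-3$, and every facet containing $d$ contains such a vertex $l$. Since $f\ne0$, there are at least two components. Alexander duality in $\lk d$ gives $\widetilde H_{n-3}(K_N)\ne0$.

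Take a nonzero $(n-3)$-cycle $Z$ of $K_N$ with a minimal set of simplices, and regard it also as a subcomplex. Let $C_0\supset\{a,b,c\}$ be the set of vertices adjacent to all vertices of $Z$. Fix a maximal face $\sigma$ of $Z$. The cycle $\lk\sigma$ contains $C_0$ and is divided by it into arcs, one for each gap. In the joins below, subsets of $C_0$ are regarded as discrete.

For a gap $g$ the cycle $Z*g$ bounds two complementary sets of facets. Let $\Delta_g$ be the one which meets $\st\sigma$ along the arc of $g$. The chains $\Delta_g$ are linearly independent, and their sum is the set of all facets. Divide the facets into classes by joining neighbours across the ridges not in $Z*C_0$. Each $\Delta_g$ is a union of classes. Conversely, by minimality of $Z$ the boundary of a class is $Z*C_1$ for an even subset $C_1\subset C_0$, so the class is a sum of chains $\Delta_g$. Thus there are $|C_0|$ classes, each containing an arc. So the classes are exactly the $\Delta_g$.

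A vertex $d\in C_0\setminus g$ does not lie on the boundary of $\Delta_g$, and it lies in some facet outside $\Delta_g$. So it is not a vertex of $\Delta_g$. A face outside $Z*C_0$ has its whole star in one class, so it is not contained in $N$. Nor does a vertex of $C_0$ lie in $N$, as it has at most two neighbours in $\lk\sigma$. Hence $K_N=Z$ and $C_0=C$, which gives (1).

Let $G_g$ be the set of vertices of $\Delta_g$ outside $N\cup C$. If $g$ is an edge, then $\Delta_g$ is the join of $Z$ with this edge. Otherwise every facet of $\Delta_g$, and every ridge of $\Delta_g$ outside $Z*C$, has a vertex in $G_g$. This gives (2). Note that for $G_g\ne\varnothing$ the set $O_g=[m]\setminus D_g$ is connected and $\overline{O_g}=[m]\setminus G_g$.

By (1), the complement of $N$ in $\lk d$ has exactly two components, one for each gap at $d$. Both representatives of $y$ vanish on $N\cup\{d\}$. Their difference is a nonzero form $\theta_d\in\Theta_N$ with $\theta_d(d)=0$ and $f=v_d[\theta_d|_{D_g}]$. Let $\sigma\cup\{d,l\}$ be a facet of $\Delta_g$. By (F1) we have $\dim\Theta_N\leqslant2$, the form $\theta_d$ is unique, and $\theta_d(l)=1$. So $v_\sigma f=v_\sigma v_dv_l\ne0$. Since $\sigma$ was arbitrary, the first part of (4) follows. The second part follows from (F2), because $K_N$ is not a cone.

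Suppose that $\Theta_N=\langle\theta_1\rangle$. Then $\theta_1$ vanishes on $C$, so no gap is an edge. For a gap $g=\{p,q\}$ we have $f=v_p[\theta_1|_{G_g}]=v_q[\theta_1|_{G_g}]$. So $(x_p+x_q)\cdot\theta_1|_{G_g}=\sum\theta_sL_s$ in $\Z_2[K]$. Restrict this to the stars of vertices of $G_g$ and of $O_g$. By (F1), $[L_1]+v_p+v_q$ annihilates $V_{G_g}$, and $[L_1]$ annihilates $V_{O_g}$. By Lemma \ref{basic}(1), $v_p+v_q\in V_{O_g}+V_{G_g}$. This gives a form in $\Theta_N$ which is nonzero at $p$, a contradiction.
\end{proof}

\begin{definition}
The set $C$ of Proposition \ref{neck} is called a {\it necklace with class $f$} if it contains at least three nonedges. We put $U=V_{[m]\setminus N}$ and $V_g=V_{G_g}$.
\end{definition}

Every nonzero $\tau(a,b,c)$ is the class of a necklace containing $a,b,c$. A necklace is neither a $4$-cycle nor a path with three vertices, and it contains no triangle. This has three consequences. Its graph of nonedges is connected and is not a star. No vertex of $O_g$ is adjacent to both ends of the gap $g$. Two nonconsecutive vertices of $C$ have at most one common neighbour outside $N$.

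A gap $g=\{p,q\}$ is {\it even} if $\theta_p=\theta_q$, and {\it odd} otherwise. Gaps which are edges are odd by (F1). For an even gap put $\zeta_g=[\theta_p|_{G_g}]$, so that $\zeta_gv_p=\zeta_gv_q=f$. By Lemma \ref{basic}(1),
\begin{equation}\label{rad}
\{u\in V_g\colon uV_g=0\}=\begin{cases}\langle\zeta_g\rangle,&g\text{ even},\\0,&g\text{ odd}.\end{cases}
\end{equation}

\section{Rigidity of necklaces}\label{Rsec}
\begin{proposition}\label{rigid}
Let $K$ and $K'$ be frames of $A$, and let $f$ be the class of a necklace of $K$. Then $f$ is the class of a necklace of $K'$. The two necklaces have the same number of vertices, the same space $U$, and the same collection of nonzero subspaces $V_g$.
\end{proposition}
\begin{proof}
{\it Step 1. If $G_g\ne\varnothing$, there is a set $G'_g$ of vertices of $K'$ with $V'_{G'_g}=V_g$ and $R'_{G'_g}=R_{G_g}$.}

Let $j\in G_g$ and $k\in O_g$. The set $\{j,k\}^\perp\subset N\cup g$ misses a vertex of $N$ and a vertex of $g$. Each of its subsets spans a cone or a proper subcomplex of $K_N$, and so has $\widetilde H_{n-3}=0$. Therefore all $\tau(j,k,l)$ vanish by Proposition \ref{neck}(1), and {\it all twists at $\{j,k\}$ are trivial} by (\ref{AD}). Also $v_j\ne v_k$, since otherwise $\{j,k\}^\perp$ would span $\lk j$, which contains the link of an edge.

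Choose representatives of $v_j,v_k$ for the frame $K'$ and write $X_jX_k=\sum\theta'_sL_s$ in $\Z_2[K']$. Lemmas \ref{reduce} and \ref{adm}, applied to the coordinate hyperplanes of $\Theta'$, give $[L_s]\in\langle v_j,v_k\rangle$ for all $s$. After changing the representatives we get $X_jX_k=\gamma\in\Z_2[\Theta']$. Then $(X_j+X_k)\gamma=\Sq^1\gamma\in\Z_2[\Theta']$. As $v_j\ne v_k$, freeness over $\Z_2[\Theta']$ gives $\gamma=0$.

Since $O_g$ and $G_g$ are connected, $(**)$ shows that $X_j$ does not depend on $k$, and $X_k$ does not depend on $j$. Let $G'_g$ be the union of the supports of the $X_j$. Its variables annihilate all $X_k$, so $V'_{G'_g}=V_g$ by Lemma \ref{basic}(1). Lemma \ref{basic}(3), applied to both frames, gives $R'_{G'_g}=R\cap V_gV=R_{G_g}$.

\smallskip
Put $G=\bigcup G_g$, $G'=\bigcup G'_g$ and $\bar R=R/R_G$. One basis of $\bar R$ is given by the nonedges in $C$ and in $N$, so $\bar R=\bar R_C\oplus\bar R_N$. Another is given by the nonedges of $K'$ disjoint from $G'$. These are the edges of a graph $\Gamma$ on $[m]\setminus G'$.

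\smallskip
{\it Step 2. $\bar R_C$ is spanned by the edges of one component $C'$ of $\Gamma$.}

The algebra $\Tor^{\Sym V}(A,\Z_2)$ depends only on $A$, and it contains $R$ in homological degree $1$. It is isomorphic to $\Tor^S(\Z_2[K],\Z_2)$, the cohomology of the moment-angle complex \cite{CPS10,BP15}. The product of $q_e$ and $q_h$ in this algebra is nonzero exactly when $e$ and $h$ are the diagonals of a chordless $4$-cycle. These products, one for each such cycle, are linearly independent. The same holds for $K'$.

Let $q,q^*\in\bar R$ correspond to two edges of $\Gamma$ with a common vertex. Their product is zero. Its coefficients at the $4$-cycles with one diagonal in $C$ and the other in $N$ give $q_C\otimes q^*_N=q^*_C\otimes q_N$. Since $q$ and $q^*$ are distinct and nonzero, and the field is $\Z_2$, both lie in $\bar R_C$ or both lie in $\bar R_N$.

The same argument applies with the frames interchanged, because any component of $\Gamma$ is joined in $K'$ to all other vertices of $\Gamma$. As the graph of nonedges of $C$ is connected, $\bar R_C$ lies in the span of one component $C'$. This component has at least three edges, so by the preceding paragraph its span lies in $\bar R_C$.

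\smallskip
{\it Step 3. $v'_k\in U$ for all $k\in C'$.}

By (F1), the kernel of $V\otimes R\to\Sym^3V$ is spanned by the syzygies $v_j\otimes q_{il}+v_l\otimes q_{ij}$ with $j,l\in B_i$. If $i\in C$, then $B_i\cap N=\varnothing$. So this kernel maps to zero in $(V/U)\otimes\bar R_C$. If $\Gamma$ contains a path $k,i,l$, the syzygy $v'_k\otimes q'_{il}+v'_l\otimes q'_{ik}$ shows that $v'_k\in U$.

Otherwise $C'$ is a star with centre $k$. Then for each nonedge $\{a,b\}\subset C$ the product $v_av_b$ is divisible by $v'_k$ in $\Sym(V/V_G)$. If $v'_k\notin U$, then $v_a$ or $v_b$ lies in $V_G$. The nonedges of $C$ do not form a star, so at least two vertices of $C$ have their classes in $V_G$. The two corresponding linear relations form a basis of $\Theta_N$ and vanish at a third vertex of $C$. This contradicts Proposition \ref{neck}(3).

\smallskip
{\it Step 4.} For $k\in C'$ we have $B'_k\subset C'\cup G'$. The classes of these vertices lie in $U$, so they annihilate $f$. Thus $v'_k$ divides $f$. By Proposition \ref{neck}, $K'$ has a necklace with class $f$ containing $C'$. It has at least as many nonedges as $C$. By symmetry the numbers are equal, so this necklace is $C'$.

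The vertices outside $C'\cup G'$ are adjacent to all of $C'$, and so they are exactly the vertices of $N'$. Hence $U'\subset U$, and $U'=U$ by symmetry. For $g\ne h$ we have $V_gV_h=0$. Also $V_g\cap V_h=0$, by (F1) applied to a facet in a third gap. So the sets $G'_g$ are pairwise disjoint and nonadjacent, and each is a union of gap sets of $K'$. By symmetry each is a single gap set. Finally, $|C|=\dim U+2-\sum\dim V_g=|C'|$.
\end{proof}

\section{Twists of marked polygons}\label{Psec}
Let $W$ be a space of dimension $l-2\geqslant1$ over $\Z_2$ with a nondegenerate symmetric form $\beta$. A {\it polygon} is a cyclic sequence $w_1,\dots,w_l$ spanning $W$, taken up to reversal, such that for $i\ne j$ we have $\beta(w_i,w_j)=1$ exactly when $i$ and $j$ are consecutive.

The relations $\sum\theta(i)w_i=0$ form a $2$-dimensional space. The functional $\theta\mapsto\theta(i)$ on it is the {\it colour} of $i$. Pairing a relation with $w_i$ gives $\theta(i-1)+\beta(w_i,w_i)\theta(i)+\theta(i+1)=0$. So consecutive colours are nonzero and distinct, and $\beta(w_i,w_i)=0$ exactly when $i-1$ and $i+1$ have the same colour. Conversely, a spanning cyclic sequence of length $l$ with nonzero and distinct consecutive colours is a polygon for the intersection form of the corresponding $2$-dimensional small cover. This is the only nonzero symmetric form vanishing on all nonconsecutive pairs. Write $\theta_i$ for the nonzero relation vanishing at $i$.

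In a {\it marked polygon} some pairwise nonconsecutive members with $\beta(w_i,w_i)=0$ are called {\it marks}. The others, at least three, are called {\it vertices}. A gap between consecutive vertices is {\it even} if it contains a mark, and {\it odd} otherwise. The gaps carry distinct labels.

Let $a,b$ be distinct vertices and let $\theta$ be a relation with $\theta(a)=\theta(b)=1$. The {\it twist} $(a,b,\theta)$ adds $\sum_{a<i<b}\theta(i)w_i$ to $w_a$ and $w_b$, and reverses the order of the members and gaps between them. As in (\ref{tw}), the result is a marked polygon for $\beta$. If $a$ and $b$ are the ends of an odd gap, nothing changes.

\begin{lemma}\label{poly}
Suppose that two marked polygons in $(W,\beta)$ have the same labels, the same labels are even, and corresponding even gaps have the same marks. Then the polygons are connected by twists.
\end{lemma}

Without marks this is a combinatorial form of the known fact that isometries of the mod $2$ intersection form of a surface are realized by homeomorphisms (see \cite{GP05}).

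\begin{proof}
Let $W_0$ be the orthogonal complement of the marks. The {\it support} of $y\in W_0$ is the set of vertices $i$ with $\beta(y,w_i)=1$. Its colours add up to zero. The twist $(a,b,\theta)$ preserves the support if the sum of $\theta$ over the support strictly between $a$ and $b$ is $0$. Otherwise it changes the membership of exactly $a$ and $b$.

{\it Step 1. By twists the support of any nonzero $y\in W_0$ can be reduced to two vertices if $\beta(y,y)=0$, and to three otherwise.}

Let $a,b,c,d$ be four successive vertices of the support. If the colours of $a,b,c$ are not all distinct, some relation $\theta$ equals $1$ at all three, and $(a,c,\theta)$ removes $a$ and $c$. The same applies to $b,c,d$. In the remaining case the colours of $a$ and $d$ both equal the sum of the colours of $b$ and $c$, and any twist $(a,d,\theta)$ removes $a$ and $d$. We end with two vertices $a,b$ of the same colour, or three vertices $a,b,c$ of distinct colours. Pairing with all $w_i$ shows that, respectively,
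\begin{equation}\label{short}
y=\sum_{a<i<b}\theta_a(i)w_i\qquad\text{or}\qquad y=\sum_{a<i\leqslant b}\theta_a(i)w_i+\sum_{b<i<c}\theta_c(i)w_i .
\end{equation}
Hence $\beta(y,y)$ equals $0$ in the first case and $1$ in the second.

{\it Step 2. If an isometry $\varphi$ fixes the marks, then any marked polygon $\Pi$ is connected to $\varphi\Pi$.}

For nonzero $y\in W_0$ with $\beta(y,y)=0$ let $T_y(w)=w+\beta(w,y)y$. If the support of $y$ is $\{a,b\}$, the twists $(a,b,\theta)$ and $(a,b,\theta+\theta_a)$ together turn $\Pi$ into $T_y\Pi$, by (\ref{short}). Twists commute with isometries, so Step 1 gives the claim for all $T_y$.

These transvections generate the group in question, by the following classical argument. For any $w$ the element $y=w+\varphi w$ is orthogonal to the fixed space of $\varphi$, and $\beta(y,y)=0$. If $\beta(w,y)=1$ for some $w$, then $T_y\varphi$ also fixes $w$, so its fixed space is larger. Otherwise take any nonzero $y$ of this form and replace $\varphi$ by $T_y\varphi$, which does not decrease the fixed space. Now $\beta(w,w+T_y\varphi w)=\beta(\varphi w,y)\beta(w,y)$, and this equals $1$ for some $w$. Induction completes the step.

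{\it Step 3.} Let $u\in W_0$ be defined by $\beta(u,w)=\beta(w,w)$ for all $w$. Its support determines the Gram matrix of a polygon. By Step 2 it suffices to bring the labels and the support of $u$ into the same cyclic arrangement in both polygons.

By Step 1 we may assume that in both polygons the support of $u$ has the same size, equal to $0$, $2$ or $3$. It divides each polygon into arcs, along which two colours alternate. Twists inside an arc, with $\theta$ equal to $1$ on both colours, preserve the support and permute the gaps of the arc arbitrarily. This settles the case $u=0$. If $u\ne0$ is the sum of the marks of a set of gaps, then this set is one of the two arcs in both polygons, and again we are done.

In the remaining cases every arc contains an odd gap. Indeed, for three arcs the number of odd gaps in each is odd. For two arcs it is even, and it is nonzero by (\ref{short}). Let $b$ be a vertex of the support. Take $c$ in the arc before $b$ and $d$ in the arc after $b$, each separated from $b$ by an odd number of odd gaps. Then $(c,d,\theta_b)$ is a twist preserving the support. So we can exchange any two sets of gaps taken from different arcs, provided each set has an odd number of odd gaps.

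With three arcs we can thus reduce two of them to a single odd gap each. With two arcs we can reduce one of them to two odd gaps. Exchanges of single odd gaps give these gaps prescribed labels. Finally we put the gaps within the arcs in a prescribed order.
\end{proof}

\section{Matching the necklaces of two frames}\label{Ssec}
Fix a frame $K'$ of $A$ and a necklace class $f$.

\begin{definition}
A frame $K$ is {\it adapted at $f$} if its necklace $C$ can be identified with $C'$ so that gaps correspond to gaps with the same $V_g$, and
$$
v_c+v'_c\in V_g+V_h\qquad\text{for each }c\in C,\text{ where }g,h\text{ are the gaps at }c .
$$
\end{definition}

\begin{proposition}\label{adapt}
Any frame can be made adapted at $f$ by twists at nonedges of its necklace $C$.
\end{proposition}
\begin{proof}
By Proposition \ref{rigid} and (\ref{rad}), the objects $U$, $V_g$ and $\zeta_g$ are common to $K$ and $K'$. Label the gaps of both necklaces so that equal labels have equal $V_g$. Choose functionals $\rho_g$ on $V_g$ with $\rho_g(\zeta_g)=1$ for even $g$ and $\rho_g=0$ for odd $g$. Put
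$$
W=U\Big/\sum_g\ker\rho_g .
$$
The images of the $v_c$ and the $\zeta_g$, in their cyclic order, span $W$, and the space of relations is $\Theta_N$. For an even gap $g=\{p,q\}$ the relation $\theta_p$ has coefficient $1$ at $\zeta_g$. So consecutive colours are nonzero and distinct. We obtain a marked polygon $\Pi$, with marks $\zeta_g$, for a form $\beta$ on $W$. We claim that for $y,z\in U$
\begin{equation}\label{prod}
yz=\beta(y,z)f\qquad\text{if each }V_g\text{ is annihilated by }y\text{ or by }z .
\end{equation}

Take representatives $Y,Z$ vanishing on $N$. On each $D_g$ one of them agrees with a form in $\Theta_N$. This follows from Lemma \ref{basic}(1) if $G_g\ne\varnothing$, and from oddness of $g$ otherwise. Let $T_g\in\Theta_N\otimes\Z_2^{D_g\setminus N}$ be the tensor product of that form with the restriction of the other representative. We view $T_g$ as a function with values in $\Theta_N$. Under multiplication it gives the restriction of $YZ$ to $D_g$.

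At a common vertex $c$ of gaps $g$ and $h$, both $T_g(c)$ and $T_h(c)$ take the value $Y(c)Z(c)$ at $c$. So they differ by $\epsilon_c\theta_c$ with $\epsilon_c\in\Z_2$. Put $\epsilon=\sum\epsilon_c$. If $\theta,\theta^*$ is a basis of $\Theta_N$, adding $\theta\otimes\theta^*+\theta^*\otimes\theta$ to $T_g$ preserves the product and changes $\epsilon_c$ at both ends of $g$. Hence we may assume that $\epsilon_c=\epsilon$ at one vertex $c$ and that it vanishes at the others. Add $\epsilon\,\theta_c\otimes x_c$ to $T_g$ for one gap $g\ni c$. The tensors now glue to an element of $\Theta_N\otimes S_1$, whose product in $\Z_2[K]$ is $YZ+\epsilon\,x_c\cdot\theta_c|_{D_g}$. So $yz=\epsilon f$ by Proposition \ref{neck}(3). The same computation in the face ring of the polygon has the same numbers $\epsilon_c$ and gives $\beta(y,z)=\epsilon$. This proves (\ref{prod}).

Now consider the cyclic sequence of the $v'_c$ and the $\zeta_g$ in $W$. By (\ref{prod}), $\beta$ vanishes on its nonconsecutive pairs, except possibly on $(v'_p,v'_q)$ for an even gap $g=\{p,q\}$. For such a gap $\beta(\zeta_g,v'_q)=1$. Replacing $v'_p$ by $v'_p+\zeta_g$ where necessary removes these exceptions and creates no others. This adds the colour of $p$ to that of the mark, so consecutive colours stay nonzero and distinct. As $\beta\ne0$, the modified sequence is a marked polygon $\Pi'$ for $\beta$.

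By Lemma \ref{poly}, twists turn $\Pi$ into $\Pi'$. Each twist $(a,b,\theta)$ which changes the polygon comes from a twist of the frame at $\{a,b\}$. For $H$ take all vertices of $C$ and of the sets $G_g$ lying strictly between $a$ and $b$. The shift lies in $U$, so the sets $N$, $C$ and $G_g$ are preserved.

After these twists the necklaces have the same cyclic sequence of labels, and $v_c+v'_c=\sum u_g$ with $u_g\in V_g$. If $c\notin g$, then $\rho_g(u_g)=0$. Moreover $u_gV_g=0$, because $v_c$, $v'_c$ and all $u_h$ with $h\ne g$ annihilate $V_g$. By (\ref{rad}), $u_g=0$.
\end{proof}

\begin{lemma}\label{stable}
Let $K$ be adapted at $f$, and let $e$ be a nonedge which is not a pair of nonconsecutive vertices of $C$. After a twist at $e$ the frame is still adapted at $f$. Up to renaming the vertices of $e$, the set $C$ and its cyclic order are unchanged.
\end{lemma}
\begin{proof}
If $e\cap C=\varnothing$, the elements $v_c$ do not change. By Propositions \ref{neck}(4) and \ref{rigid} they still form the necklace. They also determine its gaps: the ends of a gap with $V_g\ne0$ are the vertices with $v_cV_g\ne0$, and the other gaps are the pairs with $v_cv_d\ne0$.

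Let $e=\{c,j\}$ with $c\in C$, so that $j\notin N$. If $j\in G_g$ and $c\notin g$, the twist is trivial by Step 1 in the proof of Proposition \ref{rigid}. Otherwise $e\subset G_g\cup g$ for some gap with $G_g\ne\varnothing$. The connected set $O_g$ is disjoint from $e\cup e^\perp$, so we may assume that $O_g\subset H^*$. Then $H\subset G_g$, and the shift lies in $V_g$. The claim follows.
\end{proof}

\section{Cohomological rigidity of aspherical small covers}\label{Msec}
\begin{proof}[Proof of Theorem \ref{alg}]
We use induction on $r$. If $r=0$, then $A=\Z_2[K]$. The linear part of a minimal prime of $A$ is spanned by the variables outside a facet. The lines $\langle x_i\rangle$ are the minimal nonzero intersections of these subspaces, since any vertex $j\ne i$ lies in a facet avoiding $i$. So the frame is unique.

Let $r\geqslant1$. Fix the frame $K'$ and an algebra $\widehat A$ as in Section \ref{Lsec}. We modify $K$ in two stages and then lift it to $\widehat A$.

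{\it First we make $K$ adapted at all necklace classes.} By Proposition \ref{rigid} the finite set of these classes does not depend on the frame. Let $e$ be a pair of nonconsecutive vertices of a necklace $C$. Then $e^\perp$ spans $K_N$ or a cone over it, so $N$ is its only subset with $\widetilde H_{n-3}\ne0$. Since $N$ determines the necklace and its class, $e$ lies in no other necklace. So we can apply Proposition \ref{adapt} to the classes one after another, and by Lemma \ref{stable} the classes already treated remain adapted.

{\it Next we make all nonedges liftable.} Let $K$ be adapted at all classes, and let $C$ be a necklace. For $c\in C$ the element $v_c$ has a lift $X_c\in\Z_2[K']$ which vanishes on $D'_g$ unless $c\in g$. The product of three distinct $X_c$, or of two nonconsecutive ones, vanishes on every $D'_g$ and so is zero. Hence all pairs of nonconsecutive vertices of necklaces are liftable. Also all $\tau(a,b,c)$ vanish, since a nonzero one would be the class of a necklace containing $a,b,c$.

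If some nonedge $e$ is not liftable, Lemma \ref{reduce} decreases the number of such nonedges by twists at $e$. By Lemma \ref{stable} the frame remains adapted at all classes. After finitely many steps all nonedges are liftable.

{\it Finally we lift the frame.} For each nonedge $\{i,j\}$ choose lifts of $v_i$ and $v_j$ with zero product in $\widehat A$. Since $B_i$ is connected, $(**)$ shows that the lift $X_i$ of $v_i$ does not depend on $j$. The space $\widehat R$ of quadratic relations of $\widehat A$ maps isomorphically onto $R$, because both have bases indexed by the nonedges of $K'$. So the products $X_iX_j$ along the nonedges of $K$ span $\widehat R$. Every generator of the frame $K'$ of $\widehat A$ is a factor of a nonzero element of $\widehat R$, so the $X_i$ span $\widehat A_1$.

Thus $x_i\mapsto X_i$ presents $\widehat A$ as the quotient of $\Z_2[K]$ by a subspace of $\Theta$. This is a frame of $\widehat A$. By induction it is connected to the frame $K'$ of $\widehat A$ by twists, and these descend to twists of frames of $A$.
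\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ and $K'$ be dual to the polytopes of $M$ and $M'$. Identify the two cohomology rings with one algebra $A$ by the given isomorphism. As $K$ is flag, the ideal of relations of $A$ is generated by quadrics. This ideal is also $I_{K'}/\Theta'I_{K'}$, so $I_{K'}$ is generated by quadrics and $K'$ is flag.

By Theorem \ref{alg} and Proposition \ref{geom} there is a $V^*$-equivariant homotopy equivalence $\RZ_K\to\RZ_{K'}$. It descends to a homotopy equivalence $M\to M'$ which preserves the line bundles given by the characters of $V^*$. So it induces the identity on $V$, and hence on $A$.

For $n\leqslant4$ Proposition \ref{geom} gives a PL homeomorphism. In these dimensions a PL homeomorphism of smooth manifolds is homotopic to a diffeomorphism (see \cite{HM74}).

Let $n\geqslant5$. Since $K$ is flag, the universal cover of $\RZ_K$ is a CAT(0) cubical complex \cite{D08}. We use the theorem of A.~Bartels and W.~L\"uck \cite{BL12}: if the fundamental group of a closed aspherical manifold of dimension at least $5$ acts properly, cocompactly and isometrically on a finite-dimensional CAT(0) space, then any homotopy equivalence between it and a closed manifold is homotopic to a homeomorphism. This completes the proof.
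\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The implication (1)$\Rightarrow$(2) is clear, and (2)$\Rightarrow$(3) holds by asphericity. Theorem \ref{alg} gives (3)$\Rightarrow$(4). Twists preserve the algebra, so Theorem \ref{main} gives (4)$\Rightarrow$(1).
\end{proof}

\begin{remark}
The proof of the statement about homeomorphisms uses only that $K$ and $K'$ are PL spheres. So it applies to all aspherical real loci of smooth complete toric varieties, projective or not. Theorem \ref{main} also gives a positive answer, in the aspherical case, to the question of S.~Choi and H.~Park \cite[Question 4.9]{CP17} whether the mod $2$ cohomology ring of a small cover determines its rational cohomology ring.
\end{remark}

\section{Small covers over Pogorelov and almost Pogorelov polytopes}\label{Esec}
For $n\geqslant3$ a nontrivial twist has $\widetilde H_{n-3}(K_N)\ne0$. Then $N$ contains a nonedge, and $K$ contains a chordless $4$-cycle. This gives Theorem \ref{Pog} together with its analogue for all compact right-angled hyperbolic $4$-polytopes.

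\begin{corollary}
Let $n\geqslant3$, and let $K_P$ be flag without chordless $4$-cycles. Then $H^*(M(P,\Lambda))\simeq H^*(M(P',\Lambda'))$ as graded rings if and only if the pairs $(P,\Lambda)$ and $(P',\Lambda')$ are equivalent.
\end{corollary}

For almost Pogorelov polytopes, such as the associahedron $As^3$ and the permutohedron $Pe^3$, one local move remains.

\begin{corollary}
Let $P$ be an almost Pogorelov polytope. Then the manifolds $M(P,\Lambda)$ and $M(P',\Lambda')$ are diffeomorphic if and only if their graded cohomology rings are isomorphic, and if and only if $(P',\Lambda')$ is equivalent to a pair obtained from $(P,\Lambda)$ by moves of the following kind. If a quadrangle $F_k$ is surrounded by the belt $(F_a,F_c,F_b,F_d)$ and $\lambda_c=\lambda_d=\lambda_a+\lambda_b$, replace $\lambda_k$ by $\lambda_k+\lambda_c$.
\end{corollary}
\begin{proof}
By the proof of Proposition \ref{geom}, for $n=3$ it suffices to consider twists with $N=\{c,d\}$ a nonedge. The $4$-belt $(F_a,F_c,F_b,F_d)$ surrounds a quadrangle $F_k$, and we may take $H=\{k\}$. The polytope does not change. The function $\Lambda$ changes only if $\theta(\lambda_k)=1$ and $\lambda_a\ne\lambda_b$. In that case $\lambda_k+\lambda_a$ and $\lambda_k+\lambda_b$ are distinct nonzero vectors of the plane $\ker\theta$, and both differ from $\lambda_c$ and $\lambda_d$. So $\lambda_c=\lambda_d=\lambda_a+\lambda_b$. Conversely, under this condition the required $\theta$ exists, because $\lambda_a,\lambda_c,\lambda_k$ form a basis.
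\end{proof}

\end{document}
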